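# Elliptic equilibria with convex twist: local integrability is nowhere dense and divergence of the Birkhoff normal form is stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider real analytic Hamiltonians with an elliptic equilibrium and $d\ge3$ degrees of freedom. A typical one is known to be non-integrable near the equilibrium and to have a divergent Birkhoff normal form. These results leave open whether the exceptional Hamiltonians are dense in the analytic topology, a question raised by Krikorian. In an open class, defined by convexity and a sign condition on the twist, we prove that locally integrable Hamiltonians are nowhere dense. So are the Hamiltonians with a Diophantine frequency and a convergent normal form. The proof reads the obstruction to integrability in a space of leaves, a step that resembles Bittmann's work on doubly-resonant saddle-nodes.

## 1. Introduction

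We study real analytic Hamiltonians near the origin of $\mathbb R^{2d}$ of the form
$$H(z)=\omega\cdot I+O(|z|^3),\qquad I_j=\tfrac12\,(z_j^2+z_{d+j}^2),\qquad \omega\in\mathbb R^d. \tag{1.1}$$
When $\omega$ is non-resonant, a formal symplectic change of coordinates turns $H$ into a power series $N(I)$, its **Birkhoff normal form**.

Siegel [Si] proved that the change of coordinates diverges generically. Pérez-Marco [PM] showed that, for fixed $\omega$, the series $N$ either always converges or typically diverges. Gong [Go] and Fayad [Fa] gave divergent examples, and Krikorian [Kr] proved that divergence is prevalent.

None of these results says that non-integrability or divergence survives *all* small perturbations. Krikorian [Kr, §1.1, Question 4] asks, for symplectic maps, whether every system can be approximated on a fixed complex domain by systems with a convergent normal form, of arbitrarily small radius of convergence. He also raises the possibility of approximation by locally integrable systems.

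For Hamiltonian flows this question bears on Arnold's instability conjecture. Fayad, Paradela, Saprykina and Seara [FPSS] prove, under suitable assumptions, that Lyapunov instability is dense among locally integrable analytic Hamiltonians. They point out that reaching arbitrary Hamiltonians in this way requires the density of local integrability. We show that this density fails.

### 1.1. Scope of the paper

Our method has a parallel in Bittmann [Bi]. There, the obstruction to gluing sectorial normalizations is read in the space of leaves, as a Laurent series whose coefficients depend only on the resonant monomial. The normalizations are mere germs, yet these coefficients are analytic over the whole range of that monomial. We use no theorem of [Bi], but a similar phenomenon occurs here for a different foliation.

The role of the resonant monomial is played by the parameter $s$ of a ray of frequencies $(1+s)\omega'$, where $\omega'$ has a rational direction close to $\omega$. The obstruction to the existence of a torus of closed leaves is a Laurent series in the angles. Its coefficients are analytic in $s$ on a range that does not depend on the neighborhood where $H$ is integrable. Integrability in a tiny ball therefore produces tori at a definite distance from the origin. We then show that a small perturbation forbids such tori.

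### 1.2. Definitions and previous results

We write $|k|=\sum|k_j|$ for $k\in\mathbb Z^d$, and $B_\rho$ for the ball of radius $\rho$ in $\mathbb C^{2d}$. We denote by $\mathcal H_\rho$ the real Banach space of bounded holomorphic functions on $B_\rho$ that are real on $\mathbb R^{2d}$ and have the form (1.1). The vector $\omega=\omega(H)$ is **Diophantine** if $|k\cdot\omega|\ge\gamma|k|^{-\tau}$ for some $\gamma,\tau>0$ and all $k\neq0$.

**Definition 1.1.** $H$ is **locally integrable** if $H\circ\Phi$ is a function of $I$ for some real analytic symplectic germ $\Phi$ tangent to the identity.

For non-resonant $\omega$, this is equivalent to the existence of $d$ independent commuting analytic integrals, by Ito's theorem [It].

If $k\cdot\omega\ne0$ for $0<|k|\le4$, an analytic symplectic germ tangent to the identity brings $H$ to the form
$$\omega\cdot I+\tfrac12AI\cdot I+O(|z|^5). \tag{1.2}$$
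The symmetric matrix $A$, called the twist, is an invariant and depends continuously on $H$.

**Definition 1.2.** The pair $(\omega,A)$ is **admissible** if $k\cdot\omega\neq0$ for $0<|k|\le4$, the matrix $A$ is positive definite, and all entries of $v=A^{-1}\omega$ are positive. We denote by $\mathcal U_\rho\subset\mathcal H_\rho$ the open set of Hamiltonians whose pair is admissible.

Every $\omega$ with a positive entry and no resonance of order at most $4$ occurs in $\mathcal U_\rho$. In particular, the quadratic part may be indefinite.

### 1.3. Main results

Let $d\ge3$ and $0<\rho'\le\rho$.

**Theorem 1.3.** *There is an open and dense set $\mathcal O_{\rho'}\subset\mathcal U_\rho$, no element of which is a uniform limit on $B_{\rho'}$ of locally integrable elements of $\mathcal H_{\rho'}$.*

**Theorem 1.4.** *The set $\mathcal O_{\rho'}$ can be chosen so that, in addition, none of its elements is a uniform limit on $B_{\rho'}$ of Hamiltonians with a Diophantine frequency and a convergent Birkhoff normal form. In particular, the normal form diverges for every $H\in\mathcal O_{\rho'}$ with Diophantine frequency.*

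**Corollary 1.5.**

1. *A Baire generic $H\in\mathcal U_\rho$ admits neither kind of approximation on any complex neighborhood of the origin.*
2. *There are polynomial Hamiltonians with Diophantine frequency such that every Hamiltonian with the same quadratic part, close enough in $\mathcal H_\rho$, has a divergent normal form.*

Item 2 answers the Hamiltonian form of Krikorian's question, at fixed frequency, in the negative.

**Remark 1.6.** The proof uses the extra parameter that a flow has and a map lacks. It says nothing about symplectic maps, about $d=2$, or about non-admissible twists. In Theorem 1.4 the approximating frequencies are Diophantine, whereas in Theorem 1.3 they are arbitrary. To our recollection, Krikorian has announced a positive density result for maps of the plane. It is not used here and does not conflict with our statements.

**Remark 1.7.** Several ingredients have close precedents.

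- The analytic continuation of periodic tori in a parameter is due, for families of twist maps, to Arnaud, Massetti and Sorrentino [AMS].
- Riccati inequalities are a standard tool of converse KAM theory [MMS].
- Bessi [Be] destroyed analytic tori with a pendulum and a second harmonic. The integral in Section 5 is of Poincaré–Melnikov type.
- Analytic families of tori with frequencies parallel to $\omega$ appear in [EFK].
- Newton schemes driven by formal information go back to Rüssmann [Ru]; see also [LS].

### 1.4. Outline of the paper

Section 2 collects the tools. In Section 3 we prove the main results, assuming three propositions. These are proved in Sections 4, 5 and 6.

## 2. Background

### 2.1. Normal forms

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. On $\mathbb T^d\times\mathbb R^d$ the equations of motion are $\dot\theta=\partial_rH$, $\dot r=-\partial_\theta H$, and $\{F,G\}=\partial_\theta F\cdot\partial_rG-\partial_rF\cdot\partial_\theta G$. We write $\langle F\rangle$ for the mean in $\theta$ and $F_k$ for the coefficient of $e^{ik\cdot\theta}$. The time-one map of $\chi$ acts on functions by the Lie transform $\exp\{\cdot,\chi\}$.

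Let $\omega$ be Diophantine and let $H=\omega\cdot r+O(r^2)$ be analytic near $\mathbb T^d\times\{0\}$. Lie transforms with $\chi=O(r^2)$ reduce $H$ to a formal series $N(r)$, its Birkhoff normal form at the torus. Any finite number of steps can be done analytically, with an arbitrarily small loss of width in $\theta$.

In Section 6 we meet two algebras of formal series in one variable, with coefficients analytic in $\theta$. In both, the Lie transforms for which $\{\cdot,\chi\}$ raises the order form a group, and $\partial_rN=\omega$ at order zero.

**Lemma 2.1.** *If such a transform sends $N$ to $N'$, and both are independent of $\theta$, then $N=N'$.*

*Proof.* Suppose that $\chi$ depends on $\theta$, and let $\chi_j$ be its first coefficient that does. The coefficient of order $j$ in $N'-N$ is $-\omega\cdot\partial_\theta\chi_j$. It is non-zero and has zero mean, which is impossible. So $\chi$ commutes with $N$. ∎

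### 2.2. A theorem of Moser

We use the following form of Moser's theorem on modifying terms [Mo]; see [Fe] for Herman's Hamiltonian formulation.

**Theorem 2.2.** *Let $\omega$ be Diophantine. Let $G_\eta(\theta,r)$ be real analytic in $(\eta,\theta,r)$ near $\{0\}\times\mathbb T^d\times\{0\}$, with $G_0=\omega\cdot r$. There are germs $e(\eta)\in\mathbb R$, $\beta(\eta)\in\mathbb R^d$ and exact symplectic maps $\Psi_\eta$, all real analytic in their variables including $\eta$, such that $\beta(0)=0$, $\Psi_0=\mathrm{id}$ and*
$$(G_\eta-\beta(\eta)\cdot r)\circ\Psi_\eta=e(\eta)+\omega\cdot r+O(r^2).$$

### 2.3. Invariant Lagrangian graphs

Let $p=P(\theta)$ be a smooth Lagrangian graph over $\mathbb T^d$, invariant under the flow of $K(\theta,p)$. Assume that $c\le K_{pp}\le c^{-1}$ on the graph, and put $\Sigma=\partial_\theta P$. The function $K$ is constant on the graph. Differentiating this identity twice gives, along orbits,
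$$\dot\Sigma+\Sigma K_{pp}\Sigma+\Sigma K_{p\theta}+K_{\theta p}\Sigma+K_{\theta\theta}=0 .$$
For a unit vector $e$, the function $q=\Sigma e\cdot e$ therefore satisfies
$$\dot q=-K_{pp}\Sigma e\cdot\Sigma e-2\,\partial_e\partial_pK\cdot\Sigma e-\partial_e^2K. \tag{2.1}$$

**Lemma 2.3.** *Assume that $|K_{\theta\theta}|+|K_{\theta p}|^2\le\alpha$ on the graph.*

1. *We have $|\Sigma|\le C\sqrt\alpha$, where $C$ depends only on $c$ and $d$.*
2. *If also $|\partial_e\partial_\theta K|+|\partial_e\partial_pK|\le\beta\le1$ on the graph, then $|\Sigma e|\le C'\beta^{1/4}$, where $C'$ depends only on $c,d,\alpha$.*

*Proof.* At a point where $|q|$ is maximal we have $\dot q=0$, so (2.1) gives $|\Sigma e|^2\le C\alpha$ there. Hence $|q|\le C\sqrt\alpha$ everywhere. As $\Sigma$ is symmetric and $e$ is arbitrary, item 1 follows.

In item 2 the same argument gives $|q|\le C\sqrt\beta$. Integrating (2.1) yields $\int_0^1|\Sigma e|^2dt\le C\sqrt\beta$ along every orbit. The matrix equation gives $|\frac d{dt}\Sigma e|\le C|\Sigma e|+C\beta$, and Gronwall's inequality concludes. ∎

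### 2.4. An interpolation inequality

Let $\mathcal X=\mathbb T^d\times S^{d-1}$, and let $\mathcal X_\sigma$ be the set of complex $(\theta,u)$ with $u\cdot u=1$, $|\operatorname{Im}u|<\sigma$ and $|\operatorname{Im}\theta_j|<\sigma$ for all $j$.

**Lemma 2.4.** *Let $\sigma$ be small and $D\ge1$. If $g$ is holomorphic on $\mathcal X_\sigma$, $|g|\le e^D$ and $\|g\|_{L^2(\mathcal X)}\le1$, then $|g|\le(CD/\sigma)^C$ on $\mathcal X_{c\sigma/D}$. The constants depend only on $d$.*

*Proof.* Take an analytic chart centered at a point of $\mathcal X$. On a polydisc of radius $c\sigma$, the function $g$ differs by at most $1$ from a Taylor polynomial of degree at most $CD$. This polynomial has bounded $L^2$ norm on the corresponding real cube. Expand it in products of Legendre polynomials on that cube. The Legendre polynomial of degree $j$ is bounded by $e^{j|x|}$, so those that occur are uniformly bounded for $|x|\le1/D$. The Cauchy–Schwarz inequality gives the estimate. ∎

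## 3. Proofs of the main theorems

We call $H$ **prepared** if it has the form (1.2) with an admissible pair. A family of prepared Hamiltonians is **bounded** if its members are holomorphic and uniformly bounded on a common ball, and their pairs lie in a compact set of admissible pairs.

For such a family, fix $\kappa>0$ so that the closed balls of center $v$ and radius $2\kappa$ lie in the open positive orthant. Fix $c_1>0$ with $8c_1\|A^{-1}\|\le\kappa$. We use the symplectic polar coordinates $(\theta,I)$ and put
$$D_s=\{I:\ |I-sv|\le\kappa s\}.$$
A vector is **periodic** if it is a non-zero real multiple of an integer vector.

**Definition 3.1.** Let $\Omega$ be periodic, and let $T>0$ be minimal with $T\Omega\in2\pi\mathbb Z^d$. An **$s$-torus of frequency $\Omega$** is a smooth invariant Lagrangian graph $I=P(\theta)\in D_s$ on which every lifted orbit satisfies $\theta(T)=\theta(0)+T\Omega$.

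We say that $H$ has **property (C)** if it is locally integrable, or if its frequency is Diophantine and its normal form converges. This property is invariant under analytic symplectic germs tangent to the identity.

**Proposition 3.2 (propagation).** *For every bounded family there is $s_0>0$ with the following property. Let $H$ belong to the family, let $0<s_1<s_0$, and let $\omega'$ be periodic with $|\omega'-\omega|\le c_1s_1$. If $H$ has an $s$-torus of frequency $(1+s)\omega'$ for infinitely many $s\in[s_1,s_0]$, then it has one for every $s\in[s_1,s_0]$.*

**Proposition 3.3 (destruction).** *Let $\mathcal O\subset\mathcal U_\rho$ be open and non-empty. There are a bounded family $\mathcal B$ and, for all small $s>0$, Hamiltonians $H^s\in\mathcal O$ with the following property. Every $H\in\mathcal H_{\rho'}$ with $|H-H^s|\le e^{-1/s}$ on $B_{\rho'}$ is conjugate, by an analytic symplectic germ tangent to the identity, to a member of $\mathcal B$ that has no $s$-torus with frequency within $e^{-1/s}$ of $(1+s)\omega(H)$.*

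**Proposition 3.4 (tori near the origin).** *Let $H$ be prepared and have property (C). If $s_1>0$ is small enough and the periodic vector $\omega'$ is then close enough to $\omega$, there is an $s$-torus of frequency $(1+s)\omega'$ for all $s$ in some interval $[s_1,s_1']$ with $s_1'>s_1$.*

*Proof of Theorems 1.3 and 1.4.* Let $\mathcal Z$ be the set of elements of $\mathcal U_\rho$ that are uniform limits on $B_{\rho'}$ of Hamiltonians with property (C). It is closed in $\mathcal U_\rho$. We must show that its interior $\mathcal O$ is empty.

Suppose it is not. Apply Proposition 3.3 to $\mathcal O$, and fix a small $s$ below the threshold $s_0$ of the family $\mathcal B$. Since $H^s\in\mathcal Z$, some $H$ with property (C) lies within $e^{-1/s}$ of $H^s$. Replace $H$ by its conjugate in $\mathcal B$.

Choose $s_1<s$ small, and then a periodic $\omega'$ close to $\omega(H)$, as in Proposition 3.4. We may require $|\omega'-\omega(H)|\le\min(c_1s_1,\frac12e^{-1/s})$. Proposition 3.2 now gives an $s$-torus of frequency $(1+s)\omega'$. This contradicts Proposition 3.3. We take $\mathcal O_{\rho'}=\mathcal U_\rho\setminus\mathcal Z$. ∎

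*Proof of Corollary 1.5.* For item 1, intersect the sets $\mathcal O_{\rho/n}$, $n\ge1$. For item 2, take $H\in\mathcal O_{\rho/2}$ with Diophantine frequency. Not being a limit on $B_{\rho/2}$ is an open condition for uniform convergence on $B_{\rho/2}$. It is therefore inherited by the Taylor polynomials of $H$ of high degree, and by their small perturbations. ∎

## 4. Tori of closed leaves: proof of Proposition 3.2

### 4.1. A priori estimates

On $\mathbb T^d\times D_s$ the remainder in (1.2) is $O(s^{5/2})$, and each derivative in $I$ costs a factor $s^{-1}$. Hence $H_{II}=A+O(s^{1/2})$. By Lemma 2.3, every $s$-torus satisfies
$$|\partial_\theta P|\le Cs^{5/4}. \tag{4.1}$$

Let its frequency be $(1+s)\omega'$, with $s\ge s_1$. Average the equation $\dot\theta=\omega+AP+O(s^{3/2})$ over a period and use (4.1). We obtain
$$|P-sv|\le\tfrac14\kappa s+Cs^{5/4}\le\tfrac12\kappa s, \tag{4.2}$$
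provided $s\le s_0$ and $s_0$ is small. This choice of $s_0$ depends only on the family.

The period is $T(s)=T_1/(1+s)$, where $T_1\omega'=2\pi h$ and $h\in\mathbb Z^d$. Write $(\Theta_t,\mathcal I_t)$ for the lifted flow, and put
$$F(\theta,I,s)=\Theta_{T(s)}(\theta,I)-\theta-2\pi h .$$
This analytic function vanishes on the torus.

We claim that $|\det\partial_IF|$ is bounded below there, by a constant that may depend on $T_1$ but not on the torus. Along an orbit, put $B=H_{I\theta}+H_{II}\Sigma$, which is bounded by (4.1). In the variables $\delta\theta$ and $\zeta=\delta I-\Sigma\,\delta\theta$, the variational equations are
$$\dot{\delta\theta}=B\,\delta\theta+H_{II}\zeta,\qquad \dot\zeta=-B^{\mathsf T}\zeta .$$
If $\dot M=BM$ and $M(0)=\mathrm{Id}$, it follows that
$$\partial_IF=M(T)\int_0^TM^{-1}H_{II}(M^{-1})^{\mathsf T}dt .$$
The integrand is positive definite, and $M^{\pm1}$ are bounded on $[0,T_1]$. This proves the claim.

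### 4.2. Continuation of the obstruction

Let $\mathcal S\subset[s_1,s_0]$ be the set of parameters for which the torus exists. Let $\bar s$ be an accumulation point of $\mathcal S$, and choose distinct $s_n\to\bar s$ with tori $P_n$. By (4.1) we may assume that $P_n\to\bar P$ uniformly.

The graph of $\bar P$ is invariant and satisfies (4.2). On it, $F(\cdot,\cdot,\bar s)=0$ and $\partial_IF$ is invertible. By the implicit function theorem, the zero set of $F$ near this graph is a graph $I=\Pi(\theta,s)$, analytic in $\theta$ and in $s$ near $\bar s$. For large $n$ we have $P_n=\Pi(\cdot,s_n)$.

The leaves issued from the graph of $\Pi(\cdot,s)$ close up in the angles. The obstruction to their forming an invariant torus is
$$\mathcal I_t(\theta,\Pi(\theta,s))-\Pi\big(\Theta_t(\theta,\Pi(\theta,s)),s\big)=\sum_k\Delta_k(t,s)\,e^{ik\cdot\theta},\qquad 0\le t\le T_1 .$$
The coefficients $\Delta_k$ are analytic in $s$ on a common neighborhood of $\bar s$, and vanish at the $s_n$. So they vanish identically. The same argument applies to the antisymmetric part of $\partial_\theta\Pi$.

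Thus, for all $s$ near $\bar s$, the graph of $\Pi(\cdot,s)$ is invariant and Lagrangian. It lies in $D_s$ by (4.2), so it is an $s$-torus of frequency $(1+s)\omega'$.

The set of accumulation points of $\mathcal S$ is therefore open and closed in $[s_1,s_0]$, and contained in $\mathcal S$. It is non-empty if $\mathcal S$ is infinite. ∎

## 5. A double resonance: proof of Proposition 3.3

### 5.1. Choice of the Hamiltonians

Start with an element of $\mathcal O$, and write $\Lambda=\{k\in\mathbb Z^d:k\cdot\omega=0\}$. A small change of $\omega$ makes $\Lambda=\mathbb Zk_1$, with $\ell=|k_1|\ge8$. Since $d\ge3$, a much smaller change inside $k_1^\perp$ then makes $\Lambda$ of rank two, with
$$m=\min\{|k|:k\in\Lambda\setminus\mathbb Zk_1\}>3\ell .$$

Let $(k_1,k')$ be a basis of $\Lambda$. If $k=ik'+jk_1$ with $|i|\ge2$, rounding $k/i$ gives an element of $k'+\mathbb Zk_1$ of length at most $(|k|+\ell)/2<|k|$. So the minimum is attained at a vector $k_2$ that forms a basis with $k_1$, and only at vectors in $\pm k_2+\mathbb Zk_1$.

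Complete $k_1,k_2$ to a basis $k_1,\dots,k_d$ of $\mathbb Z^d$, and put
$$\varphi_i=k_i\cdot\theta,\qquad G_{ij}=k_i\cdot Ak_j,\qquad g=G_{11},\qquad \mu=G_{12}/g .$$
After a small change of the quartic terms, we have $\mu\notin\mathbb Z$.

Let $M>m$ be an integer, to be fixed below. For every $H$ close to our Hamiltonian on $B_{\rho'}$, Birkhoff's procedure removes the monomials of degree less than $M$ whose harmonic is not in $\Lambda$. The result is
$$N_0(I)+R_1(I,\varphi_1)+R_2(I,\varphi_1,\varphi_2)+R_3,\qquad R_3=O(|z|^M). \tag{5.1}$$
Here $R_1$ collects the harmonics in $\mathbb Zk_1\setminus\{0\}$, and $R_2$ those in $\Lambda\setminus\mathbb Zk_1$. The coefficients are Lipschitz functions of $H$, and the Hamiltonians (5.1) form a bounded family.

The lowest terms of $R_1$ and $R_2$ have degrees $\ell$ and $m$. For a suitable origin of $\varphi_1$, their values at $I=sv$ are
$$a\,s^{\ell/2}\cos\varphi_1\qquad\text{and}\qquad s^{m/2}V,\quad V=\operatorname{Re}\big(e^{i\varphi_2}Q(\varphi_1)\big),$$
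where $Q$ is a trigonometric polynomial.

Adding a resonant monomial to $H$ changes the part of (5.1) of the same degree by that monomial, and changes nothing in lower degrees. So we may first arrange that $a>0$. After that, we may still add any small complex constant to $Q$.

Let $\phi_\pm(t)=\pm4\arctan e^t$. For $\nu>0$ put
$$\mathcal M_\pm=\int_{\mathbb R}e^{i(\nu t+\mu\phi_\pm)}\Big[Q(\phi_\pm)-Q(0)-\frac\mu\nu\,Q(0)\,\dot\phi_\pm\Big]dt. \tag{5.2}$$
These numbers are linear in $Q$. For $Q=1$, the product $\nu\mathcal M_\pm$ tends to $i(e^{\pm2\pi i\mu}-1)\ne0$ as $\nu\to0$. We fix a small $\nu$ and then adjust $Q$ so that $\mathcal M_+\mathcal M_-\ne0$. This defines $H^0\in\mathcal O$. From now on $A,v,G,a,Q$ refer to $H^0$, and $\mathcal B$ consists of the forms (5.1) of the Hamiltonians near $H^0$.

Choose $e_*\in\mathbb R^d$ with $k_1\cdot e_*=0$ and $k_2\cdot e_*=1$. Put
$$\delta=(ga\,s^{\ell/2})^{1/2},\qquad \varepsilon=s^{m/2}\delta^{-2},\qquad H^s=H^0+\nu\delta\;e_*\cdot I .$$
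Both $\delta$ and $\varepsilon$ are constant multiples of powers of $s$. We have $\delta=O(s^2)$ and $\varepsilon^{1/4}=O(\delta)$.

Suppose the proposition fails along a sequence $s\to0$. We then have Hamiltonians (5.1) with $s$-tori whose frequencies satisfy
$$\Omega=(1+s)\omega(H^0)+O(\delta),\qquad k_1\cdot\Omega=O(e^{-1/s}),\qquad k_2\cdot\Omega=\nu\delta\,(1+O(s)). \tag{5.3}$$

### 5.2. Rescaling

Let $\bar c$ be the mean of $P$. Write $I=\bar c+\delta\sum p_ik_i$, and multiply the time variable by $\delta$. The flow becomes that of $K=\delta^{-2}H$ in the variables $(\varphi,p)$, and the torus becomes a graph $p=p(\varphi)$ of zero mean.

On the graph, $K_{pp}=G+O(s)$, $K_{\varphi\varphi}=O(1)$ and $K_{\varphi p}=O(\delta/s)$. By Lemma 2.3, $\Sigma=\partial_\varphi p$ is bounded, and hence so is $p$. It follows that $\Omega=\nabla N_0(\bar c)+O(\delta)$, and so $\bar c=sv+O(s^2)$.

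For bounded $p$ we thus have, with errors estimated in $C^2$ and up to an additive constant,
$$K=K_0(\varphi_1,p)+\varepsilon K_1(\varphi_1,\varphi_2,p)+K_2(\varphi,p),$$
$$K_0=\xi\cdot p+\tfrac12Gp\cdot p+g^{-1}\cos\varphi_1+O(s),\qquad K_1=V+O(s^{1/2}),\qquad K_2=O(\varepsilon^{4b}).$$
Here $\xi_1,\xi_2=O(1)$ by (5.3), and $\xi_j=O(\delta^{-1})$ for $j\geq3$. The exponent $b$ can be made as large as we wish by the choice of $M$.

Let $X=\dot\varphi$ be the vector field induced on the torus. For small $s$, it has a Lipschitz constant $C_0$ that depends only on the terms of degree at most $\ell$, and not on $M$. We fix $M$ so that $b\ge4C_0+2$.

The second part of Lemma 2.3 gives
$$\nabla p_2=O(\varepsilon^{1/4}),\qquad \nabla p_j=O(\varepsilon^{b})\quad(j\ge3). \tag{5.4}$$
The same bounds hold for $p_2$ and $p_j$ themselves, since they have zero mean. Hence $X_1=\xi_1+gp_1+O(s)$ and $X_2=\xi_2+\mu gp_1+O(s)$. Comparing with the time averages (5.3), we get
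$$X_2=\nu+\mu X_1+O(s). \tag{5.5}$$

Since $K$ is constant on the torus, $X_1^2+2\cos\varphi_1$ is constant up to $O(s)$. The constant is at least $2-O(s)$, as one sees at $\varphi_1=0$. It is at most $2+O(s)$, because $X_1=O(s)$ somewhere by (5.3). Thus
$$X_1^2=4\sin^2(\varphi_1/2)+O(s). \tag{5.6}$$

Fix a small $\alpha>0$, and consider the slab $S=\{\operatorname{dist}(\varphi_1,2\pi\mathbb Z)\le\alpha\}$. Outside the interior of $S$, the component $X_1$ has constant sign and is bounded away from zero. We assume the sign is positive. The other case is identical, with $\mathcal M_-$ in place of $\mathcal M_+$.

### 5.3. Passages through the slab

Put $L=4\log(1/\varepsilon)$.

**Lemma 5.1.** *For small $s$, every passage of an orbit through $S$ lasts at least $L$.*

*Proof.* Orbits cross the complement of $S$ in bounded time and in one direction only. The time average of $X_1$ is exponentially small, so some orbit segment $\gamma_0$ stays in $S$ for a time $1/s$.

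Suppose that a segment $\gamma$ goes from $\varphi_1=-\alpha$ to $\varphi_1=\alpha$ in time at most $L$. Project both segments to the $(\varphi_1,\varphi_2)$-plane. By (5.5), both are graphs over the variable $\varphi_2-\mu\varphi_1$. Translate $\gamma_0$ by an element of $2\pi\mathbb Z^2$ so that it lies in $|\varphi_1|\le\alpha$ and the range of this variable on the first half of $\gamma_0$ contains its range on $\gamma$. The two projections then meet.

By (5.4) and the symmetry of $\Sigma$, the field $(X_1,X_2)$ depends on $\varphi_3,\dots,\varphi_d$ only through terms $O(\varepsilon^b)$. Starting at the meeting point, Gronwall's inequality keeps the two projections within $O(\varepsilon^bLe^{C_0L})=o(1)$ of each other for a time $L+1$. During that time $\gamma$ moves a definite distance away from $S$, while $\gamma_0$ stays in $S$. This is a contradiction. ∎

**Lemma 5.2.** *If an orbit stays in $S$ for $0\le t\le L$, then $X_1=O(\varepsilon)$ at time $L/2$. Moreover, for $0\le t\le L/2$,*
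$$\operatorname{dist}(\varphi_1,2\pi\mathbb Z)+|X_1|\le Ce^{-t/2}+O(s).$$
*The same holds with time reversed.*

*Proof.* Put $w=(\partial_{p_1}K_0,-\partial_{\varphi_1}K_0)$ along the orbit. We have $(\dot\varphi_1,\dot p_1)=w+O(\varepsilon)$ and $\dot p_j=O(\varepsilon)$ for $j\ge2$. Therefore
$$\dot w=\begin{pmatrix}0&g\\ g^{-1}&0\end{pmatrix}w+O(\alpha)\,w+O(\varepsilon).$$
The matrix has eigenvalues $\pm1$, and $w$ is bounded. Integrate the contracting component from $0$ and the expanding one from $L$. This gives
$$|w(t)|\le C(e^{-t}+e^{t-L})+C\int_0^Le^{-|t-t'|}\big(\alpha|w(t')|+\varepsilon\big)dt' .$$
Divide by $e^{-t/2}+e^{(t-L)/2}+\varepsilon$ and take the supremum over $t$. For small $\alpha$, we find that $|w|$ is at most a constant times this weight.

Finally, $w=(X_1+O(\varepsilon),\,g^{-1}\sin\varphi_1+O(s))$ and $e^{-L/4}=\varepsilon$. ∎

### 5.4. The first Laurent coefficient of the transition

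Fix $\psi\in\mathbb R$, and consider an orbit with $\varphi_1=\pi$ and $\varphi_2=\psi+\mu\pi$ at time $0$. By (5.5) and (5.6), on bounded time intervals it satisfies
$$\varphi_1\to\phi_+(t),\qquad X_1\to\dot\phi_+(t),\qquad \varphi_2\to\psi+\nu t+\mu\phi_+(t).$$
By the two lemmas, there are times $t_\pm=\pm L/2+O(1)$ at which $X_1=O(\varepsilon)$ and $\operatorname{dist}(\varphi_1,2\pi\mathbb Z)=O(s)$. Between these times,
$$\operatorname{dist}(\varphi_1,2\pi\mathbb Z)+|X_1|\le Ce^{-|t|/2}+O(s). \tag{5.7}$$

Write $\partial_2=\partial/\partial\varphi_2$, and put
$$q=\partial_2p_2,\qquad \tilde q=q+\varepsilon\nu^{-1}\partial_2V(0,\varphi_2).$$
Invariance of the graph gives $X\cdot\nabla p_2=-\partial_2K$. Evaluate this identity at $t_\pm$. The term of index $1$ on the left is $O(\varepsilon^{5/4})$. Those of index $j\ge3$ are $O(\delta^{-1}\varepsilon^b)$, by (5.4) and the symmetry of $\Sigma$. Since $X_2=\nu+O(s)$ there, we obtain
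$$\tilde q(t_\pm)=o(\varepsilon). \tag{5.8}$$

On the other hand, the quadratic term in (2.1) is non-positive, so $\dot q\le-\varepsilon\,\partial_2^2V+O(\varepsilon s^{1/2})$. With (5.5), this gives
$$\frac{d\tilde q}{dt}\le\varepsilon\operatorname{Re}\Big(e^{i\varphi_2}\Big[Q(\varphi_1)-Q(0)-\frac\mu\nu Q(0)X_1\Big]\Big)+O(\varepsilon s^{1/2}).$$

Integrate from $t_-$ to $t_+$, divide by $\varepsilon$, and let $s\to0$. We have $s^{1/2}L\to0$, and (5.7) controls the tails of the integral. By (5.8), the limit is
$$0\le\operatorname{Re}\big(e^{i\psi}\mathcal M_+\big).$$
As $\psi$ is arbitrary, $\mathcal M_+=0$. This contradicts the choice of $H^0$. ∎

## 6. Tori near the origin: proof of Proposition 3.4

### 6.1. The locally integrable case

Let $H\circ\Phi=N(I)$, so that $N=\omega\cdot I+\frac12AI\cdot I+O(|I|^3)$. Let $s\in[s_1,2s_1]$ and $|\omega'-\omega|\le c_1s_1$. For small $s_1$, the solution $c$ of $\nabla N(c)=(1+s)\omega'$ satisfies $|c-sv|\le\kappa s/2$.

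The maps $z\mapsto s^{-1/2}\Phi(s^{1/2}z)$ tend to the identity in $C^1$ on compact sets. So $\Phi(\{I=c\})$ is an $s$-torus of frequency $(1+s)\omega'$.

This completes the proof of Theorem 1.3. The rest of the section is needed only for Theorem 1.4, and its notation is independent of Section 5.

### 6.2. From the equilibrium to a torus

Assume now that $\omega$ is Diophantine and that the normal form $N$ converges. Define the analytic curve $c(s)=sv+O(s^2)$ by $\nabla N(c(s))=(1+s)\omega$. With $s=\eta^2$, put
$$G_\eta(\theta,r)=\frac{H(\theta,c(s)+sr)-N(c(s))}{s(1+s)},\qquad N_\eta(r)=\frac{N(c(s)+sr)-N(c(s))}{s(1+s)} .$$
Since $v$ has positive entries, $G_\eta$ is analytic in $(\eta,\theta,r)$. We have $G_0=\omega\cdot r$ and $N_\eta=\omega\cdot r+O(r^2)$.

**Lemma 6.1.** *For small $\eta>0$, the Hamiltonian $G_\eta$ has an analytic invariant Lagrangian torus of frequency $\omega$, which is $O(\eta)$-close to $\{r=0\}$ in $C^1$. Its Birkhoff normal form at this torus is $N_\eta$.*

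*Proof.* Apply Theorem 2.2, and let $N^\sharp_\eta(r)$ be the Birkhoff normal form of $(G_\eta-\beta\cdot r)\circ\Psi_\eta$ at $r=0$. Each of its coefficients is obtained by finitely many algebraic operations, derivations and inversions of $\omega\cdot\partial_\theta$. All of them are therefore holomorphic in one and the same disc in $\eta$.

Now expand everything in powers of $\eta$, with coefficients that are formal in $r$. The formal normalization at the equilibrium becomes a Lie transform, equal to the identity at $\eta=0$, which sends $G_\eta$ to $N_\eta$. The map $\Psi_\eta$ and the normalization at the torus are Lie transforms of the same kind.

Suppose that $\beta=\beta_j\eta^j+\cdots$ with $\beta_j\neq0$. By Lemma 2.1,
$$N^\sharp_\eta=N_\eta-\eta^j\beta_j\cdot r+O(\eta^{j+1}).$$
This is impossible, since $N_\eta^\sharp$ and $N_\eta$ both have linear part $\omega\cdot r$. So $\beta=0$, and Lemma 2.1 gives $N^\sharp_\eta=N_\eta$ as formal series. Their coefficients are analytic in $\eta$, so the equality holds throughout the disc. ∎

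The Hessian of $N_\eta$ at $0$ is positive definite for small $\eta>0$. We can thus apply the following auxiliary result.

**Proposition 6.2.** *Let $H=\omega\cdot r+O(r^2)$ be real analytic near $\mathbb T^d\times\{0\}$, with $\omega$ Diophantine. Assume that its normal form $N$ converges and that $N''(0)>0$. Then for every small $r\ne0$ there is a smooth Lagrangian embedding of $\mathbb T^d$ that conjugates the linear flow of frequency $\nabla N(r)$ to the flow of $H$. It tends to the zero section in $C^1$ as $r\to0$.*

Take $\eta=\sqrt{s_1}$. In the original variables we obtain invariant Lagrangian graphs with linear flow, close to $I=s_1v$, for all frequencies in a punctured neighborhood of $(1+s_1)\omega$. These include $(1+s)\omega'$ for $s$ near $s_1$ and periodic $\omega'$ near $\omega$. Proposition 3.4 follows. It remains to prove Proposition 6.2.

### 6.3. Polar coordinates adapted to the normal form

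Put $E(r)=N(r)-\omega\cdot r$. For $u\in S^{d-1}$ and small $x$, define $r$ by $\nabla N(r)=\omega+xu$. Then $E=\frac12x^2e(x,u)$ with $e(0,u)>0$. We use $t=x\sqrt e$ as radial variable; it is no longer the time. Thus
$$E=\tfrac12t^2,\qquad\nabla N=\omega+x(t,u)\,u,\qquad dr=t^{d-1}J(t,u)\,dt\,du,\qquad \partial_{r_j}=a_j\partial_t+t^{-1}b_j .$$
The functions $x,J,a_j$ and the vector fields $b_j$ on the sphere are real analytic up to $t=0$. Moreover $J(0,u)>0$ and $\partial_tx(0,u)>0$.

Let $\mathfrak F_n$ be the space of formal series $\sum_{j\ge n}g_jt^j$ with $g_j$ real analytic on $\mathcal X$. We have $\{\mathfrak F_n,\mathfrak F_{n'}\}\subset\mathfrak F_{n+n'-1}$. For $f\in\mathfrak F_2$, Lie transforms with $\chi\in\mathfrak F_2$ reduce $N+f$ to a normal form independent of $\theta$. It is unique by Lemma 2.1.

Put $\sigma_n=\exp(-n^{1/4})$ and $W(n,R)=\{|t|<R\}\times\mathcal X_{\sigma_n}$. We say that $f$ is **of type $(n,R)$** if the following hold:

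- $f$ is real, holomorphic and bounded by $R^2$ on $W(n,R)$;
- $f\in\mathfrak F_n$;
- the normal form of $N+f$ is $N$.

Below, $\Theta$ denotes any quantity bounded by $\exp(Cn^{1/4})$. Constants depend only on $N$, $\omega$ and $d$.

**Lemma 6.3.** *Let $n$ be large and $R$ small, and let $f$ be of type $(n,R)$. Put $n'=\lfloor3n/2\rfloor$ and $R'=R(1-2n^{-1/2})$. There is a real holomorphic map $\phi:W(n',R')\to W(n,R)$, symplectic for $t\neq0$, such that $(N+f)\circ\phi-N$ is of type $(n',R')$. It is the identity on $t=0$, and it moves $\theta$, $u$ and $t/R$ by at most $\Theta e^{-\sqrt n}$.*

### 6.4. Proof of Lemma 6.3

*Step 1: a quadratic identity.* Let $\hat\chi\in\mathfrak F_n$ be given by $\hat\chi_k=f_k/(ik\cdot\nabla N)$ for $k\ne0$, so that $\{N,\hat\chi\}=\langle f\rangle-f$. Its Lie transform sends $N+f$ to
$$N+\langle f\rangle+\tfrac12\{f+\langle f\rangle,\hat\chi\}\pmod{\mathfrak F_{3n-2}} .$$
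Further normalization replaces the last term by its mean, modulo $\mathfrak F_{3n-2}$. An integration by parts gives $\langle\{f,\hat\chi\}\rangle=-\operatorname{div}_r\langle f\,\partial_\theta\hat\chi\rangle$. Since the normal form is $N$, we obtain
$$\langle f\rangle=\tfrac12\operatorname{div}_r\sum_{k\ne0}\frac{k\,f_kf_{-k}}{k\cdot\nabla N}\pmod{\mathfrak F_{3n-2}} . \tag{6.1}$$
In particular $\langle f\rangle\in\mathfrak F_{2n-1}$.

Put
$$q_k=\frac{k\cdot\omega}{k\cdot\nabla N}=\frac1{1-\lambda_kx},\qquad \lambda_k=-\frac{k\cdot u}{k\cdot\omega}.$$
Integrate (6.1) over $\{E\le t^2/2\}$, applying the divergence theorem to finite truncations. Since $k\cdot\nabla E/k\cdot\nabla N=1-q_k$, we find, modulo $t^{3n}$,
$$\sum_{k\ne0}\int f_kf_{-k}\,q_k\,J\,du=\sum_{k\neq0}\int f_kf_{-k}\,J\,du-2t^{2-d}\int_0^t\!\!\int\langle f\rangle J\,du\;t'^{\,d-1}dt' . \tag{6.2}$$
We have $|f_k|\le R^2e^{-\sigma_n|k|}$. So the right side is holomorphic and bounded by $\Theta R^4$ for $|t|<R$.

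*Step 2: the poles contribute with one sign.* Fix $k$ and a real $u$. The function $x(\cdot,u)$ is bi-Lipschitz on a fixed disc and real on the real axis. If $|\lambda_k|R$ is below a small constant, then $|q_k|\le2$ for $|t|\le R$. Otherwise $q_k$ has a single pole $t_k$ in the fixed disc. This pole is real and simple, and $|q_k(t)|\le CR/|t-t_k|$.

Call $(k,u)$ *inner* if the pole exists and $|t_k|<R(1-2/n)$. Apply Cauchy's formula on the circle of radius $R(1-1/n)$ in the inner case, and $R(1-3/n)$ otherwise. On this circle $|q_k|\le Cn$. For $g$ holomorphic and bounded on $|t|<R$ and for $j\le3n$, the coefficient of $t^j$ in $gq_k$ is therefore
$$[gq_k]_j=\mathbf 1_{\rm inner}\,\frac{x(t_k)}{t_k\,\partial_tx(t_k)}\;g(t_k)\,t_k^{-j}+O\big(nR^{-j}\sup|g|\big). \tag{6.3}$$
The fraction lies in $[\frac12,2]$ when $R$ is small.

Let $m$ be the largest even integer below $3n$. Take the coefficient of $t^m$ in (6.2), using (6.3) with $g=f_kf_{-k}J$. As $t_k$ is real, we have $f_kf_{-k}=|f_k|^2$ at $t_k$, and all pole contributions are non-negative. Hence
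$$\sum_{k\ne0}\int_{\rm inner}|f_k(t_k,u)|^2\,t_k^{-m}\,du\le\Theta R^{4-m}. \tag{6.4}$$

*Step 3: bounds on the generating function.* Write $\omega\cdot\partial_\theta\hat\chi=\sum_j\psi_jt^j$. The Laurent coefficients of this series in $\theta$ are $f_kq_k$. For $j<n'$ we have $2j\le m$, so $t_k^{-2j}\le R^{m-2j}t_k^{-m}$ in the inner case. By (6.3), (6.4) and Parseval's identity,
$$\|\psi_j\|_{L^2(\mathcal X)}\le\Theta R^{2-j}\qquad(n\le j<n').$$

We also need a crude bound in the complex domain. For complex $u$, the Diophantine condition gives $|q_k|\le2$ on $|t|\le cR|k|^{-\tau-1}$. Cauchy's estimate and summation over $k$ give, on $\mathcal X_{\sigma_n/2}$,
$$|\psi_j|\le R^{2-j}(Cn/\sigma_n)^{Cn}\le R^{2-j}\exp(Cn^{5/4}).$$

Lemma 2.4 now yields $|\psi_j|\le\Theta R^{2-j}$ on $\mathcal X_{\sigma_n/n^2}$. Inverting $\omega\cdot\partial_\theta$ costs a power of $n^2/\sigma_n$. Let $\chi$ be the truncation of $\hat\chi$ to the orders $j<n'$. Since $8\sigma_{n'}\le\sigma_n/n^2$ for large $n$, we have
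$$|\chi|\le\Theta R^2(|t|/R)^n\quad\text{for }|t|\le R,\ (\theta,u)\in\mathcal X_{4\sigma_{n'}} .$$

*Step 4: the change of coordinates.* Consider the domain $|t|\le R(1-n^{-1/2})$, $(\theta,u)\in\mathcal X_{2\sigma_{n'}}$. The Hamiltonian vector field of $\chi$ is holomorphic there and vanishes on $t=0$. By Cauchy's estimates, its components in $\theta$, $u$ and $t/R$ are at most $\Theta e^{-\sqrt n}$. Its flow $\phi^\varsigma$, $0\le\varsigma\le1$, therefore maps $W(n',R')$ into this domain. Put $\phi=\phi^1$ and
$$f'=(N+f)\circ\phi-N=f\circ\phi+\int_0^1\{N,\chi\}\circ\phi^\varsigma\,d\varsigma .$$
Schwarz's lemma for $f$ and the bound on $\chi$ give $|f'|\le\Theta e^{-\sqrt n}R^2\le R'^2$.

Formally, $f'=\langle f\rangle$ modulo $\mathfrak F_{n'}$, and $\langle f\rangle\in\mathfrak F_{2n-1}\subset\mathfrak F_{n'}$. The normal form is unchanged. So $f'$ is of type $(n',R')$. ∎

### 6.5. Proof of Proposition 6.2

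Fix a large $n_0$. After finitely many analytic Birkhoff steps, $H=N+f_0$ with $f_0$ of type $(n_0,R_0)$ for some small $R_0$. Iterating Lemma 6.3 gives maps $\phi_i$ and remainders $f_i$ of type $(n_i,R_i)$. The $n_i$ grow geometrically, so $R_i$ decreases to a limit $R_\infty>0$.

Put $\Phi_i=\phi_0\circ\dots\circ\phi_i$. By Cauchy's estimates, $\Phi_i-\Phi_{i-1}$ is bounded on $W(n_{i+1},R_{i+1})$ by $\exp(Cn_i^{1/4}-\sqrt{n_i})$. A fixed number of derivatives only changes $C$. Hence $\Phi_i$ converges with all derivatives on $\{|t|\le R_\infty/2\}\times\mathcal X$. The limit $\Phi$ is holomorphic in $t$ and equals the identity on $t=0$.

On the same set, Schwarz's lemma gives $|f_i|\le2^{-n_i}$, and the derivatives of $f_i$ also tend to zero. So, on the real domain $0<t<R_\infty/2$, the map $\Phi$ is symplectic and $H\circ\Phi=N$. The maps $\theta\mapsto\Phi(\theta,r)$ are the required embeddings. This proves Proposition 6.2, and with it Proposition 3.4 and Theorem 1.4. ∎
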